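\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[authoryear]{natbib}
\usepackage{enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{teo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cx}{\mathcal{X}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\ep}{\varepsilon}
\newcommand{\uno}[1]{\mathbf{1}_{\{#1\}}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\title{Coexistence of Arbitrarily Many Competing Contact Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $n$ contact processes on $\zz^d$ which compete for vacant sites. All types use the
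same dispersal kernel and none can displace another, so the competitive exclusion principle
predicts that, for generic birth and death rates, at most one type remains. We show that there
is no bound at all on the number of types which can remain: for every $n$ and $d$ there are a
symmetric finite range kernel and an open set of rates for which the $n$ types coexist. In our
examples the types live on widely separated time scales, so that each of them sees the slower
ones as a dynamic random environment of blocked sites. The proof computes the first effect of
local correlations which distinguishes between types with the same birth-to-death ratio, and
combines it with a Lyapunov functional for the long range limit and a block construction.
\end{abstract}

\section{Introduction}\label{sec:intr}

Fix $n\geq2$ and a symmetric probability distribution $p$ with finite support in
$\zz^d\setminus\{0\}$, the \emph{dispersal kernel}. The multitype contact process $\eta_t$
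takes values in $\cx=\{0,1,\dots,n\}^{\zz^d}$, where 0 stands for a vacant site and $i\geq1$ for
a site holding an individual of type $i$. The state of a site $z$ changes as follows:
\begin{center}
\begin{tabular}{cccll}
$0$ & $\longrightarrow$ & $i$\hspace{.3in} & at rate & $\beta_i\sum_y p(z-y)\uno{\eta(y)=i}$\\
$i$ & $\longrightarrow$ & $0$\hspace{.3in} & at rate & $\delta_i$.
\end{tabular}
\end{center}
Each type is thus a contact process for which the sites held by the other types are blocked.
The types differ only in their two rates.

Contact processes among blocked sites are best understood when the blocking is autonomous.
\citet{remenik} let sites become blocked and unblocked independently of each other, and proved
complete convergence and extinction at criticality. \citet{broman} and \citet{steif} studied a
related environment which acts on the death rate. In \citet{durrettSwindle} and
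\citet{durrettMoller} the environment is a second contact process which is allowed to overwrite
the first one, and for suitable rates the two coexist when the range is large. With a strict
hierarchy of this kind, the mean-field equations support any number of species
\citep{tilman}.

In our process there is no hierarchy, and the mean-field equations
\begin{equation}\label{eq:mf}
\dot u_i=\beta_iu_i(1-u_1-\dots-u_n)-\delta_iu_i
\end{equation}
eliminate every type whose ratio $\beta_i/\delta_i$ is not the largest. This is an instance of
the competitive exclusion principle: space is the only resource, so it should support only one
species. \citet{neuhauser} proved exclusion for two types with $\delta_1=\delta_2$ and
$\beta_1\neq\beta_2$; see \citet{mountford} for complete convergence in this case. She also showed
that two identical types can coexist when $d\geq3$, and conjectured that in general the larger
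ratio wins. For a general common kernel the conjecture is Problem 1 in \citet{durrett09}.
\citet{stover} approached it through a comparison with a variant of Remenik's model.
Coexistence on open sets of parameters has been obtained after changing the model, for instance
by adding forest fires and using different kernels \citep{chanDurrett}, by adding seasons
\citep{chanDurrettLanchier}, or by replacing $\zz^d$ with a tree \citep{coxSchinazi}.

The question behind this work is how many species a homogeneous space can support. We say that
the $n$ types \emph{coexist} if the following two properties hold:
\begin{enumerate}[label=(\roman*)]
\item For every initial configuration containing all types, with positive probability all types
are present at all times, and $\liminf_{t\to\infty}\pp(\eta_t(0)=i)>0$ for every $i\geq1$.
\item There is a translation invariant stationary distribution under which, almost surely, every
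type occupies infinitely many sites.
\end{enumerate}

\begin{teo}\label{thm:main}
For every $n\geq2$ and $d\geq1$ there are a finite range kernel $p$, which is a nonincreasing
function of the Euclidean norm on $\zz^d\setminus\{0\}$, and a nonempty open set of rates
$(\beta_i,\delta_i)_{i\leq n}\in(0,\infty)^{2n}$ for which the $n$ types coexist. The ratios
$\beta_i/\delta_i$ can be taken arbitrarily close to any given $\lambda\geq4$.
\end{teo}

\begin{rem}
An open set contains rates for which all the ratios are different, so the theorem is
incompatible with the statement in Durrett's problem. Its main content is that the exclusion
principle cannot be repaired by replacing ``one species'' with any other finite bound. The
kernel depends on $n$ and the open set is small. We prove nothing about the nearest neighbor
kernel, or about the uniform kernels on balls used by Neuhauser.
\end{rem}

Our kernels mix local and long distance dispersal, as in the plant model of \citet{harada}. Let
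$k$ be the probability density on $\rr^d$ proportional to $(1+|x|)^{-d-1}$ and let $K=k*k$. For
an integer $M$, let $K_M$ be the probability distribution on $\zz^d$ proportional to
$K(z/M)\uno{0<|z|\leq M^2}$. We take
\begin{equation}\label{eq:kernel}
p(z)=\ep\uno{|z|=1}+\theta K_M(z),\qquad \theta=1-N\ep,\qquad N=2d.
\end{equation}

Theorem \ref{thm:main} will follow from a finite-dimensional criterion. Fix $\lambda>1$ and death
rates $\delta_1,\dots,\delta_n>0$, and put
\[
v=1/\lambda,\qquad\rho=1-v,\qquad
\Sigma=\{u\in[0,\infty)^n:u_1+\dots+u_n=\rho\}.
\]
If all the ratios equal $\lambda$, every point of $\Sigma$ is an equilibrium of \eqref{eq:mf}. For
$u\in\Sigma$ let $\pi_t(a,b)$ be the transition probabilities of the chain on $\{0,\dots,n\}$ which
jumps from 0 to $i$ at rate $\lambda\delta_iu_i$ and from $i$ to 0 at rate $\delta_i$. Set
\begin{equation}\label{eq:Gamma}
b_j(t)=\lambda\pi_t(j,0),\qquad
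\Gamma_i(u)=\sum_{j=1}^n\int_0^\infty\pi_t(i,j)\,(b_j(t)-1)\,b_j'(t)\,dt,
\end{equation}
and let $\sigma(u)\in\rr^n$ be the solution of
\begin{equation}\label{eq:sigma}
v(\sigma_i-\Gamma_i)+\sum_{j=1}^n\frac{\delta_j}{\delta_i+\delta_j}\,u_j(\sigma_i-\sigma_j)=0,
\qquad 1\leq i\leq n.
\end{equation}
The chain converges exponentially fast, uniformly in $u$, and the system \eqref{eq:sigma} is
strictly diagonally dominant. Hence $\sigma$ is well defined and continuous on $\Sigma$.

\begin{teo}\label{thm:crit}
Suppose that there are $s\in\rr^n$ and $u^*\in\Sigma$, with all $u_i^*>0$, such that
\begin{equation}\label{eq:C}\tag{C}
\Psi(u):=\sum_{i=1}^n(u_i^*-u_i)\big(s_i+\sigma_i(u)\big)>0
\qquad\text{for all $u\in\Sigma$ with }\min_iu_i=0 .
\end{equation}
Let $\kappa=N(N-1)$ and $\lambda_i=\lambda(1+\kappa s_i\ep^4)$. If $\ep>0$ is small and
$M\geq M_0(\ep)$, then for the kernel \eqref{eq:kernel} the $n$ types coexist for all rates in a
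neighborhood of $(\lambda_i\delta_i,\delta_i)_{i\leq n}$.
\end{teo}

The meaning of $\sigma$ is the following. Correlations between pairs of neighbors do not by
themselves distinguish types with the same ratio. But two neighbors of a vacant site are also
correlated, because a former occupant of that site had only one parent, and the way in which
this correlation fades depends on all the death rates. It changes the relative fertility of type
$i$ by $\kappa\ep^4\sigma_i(u)$, an amount which depends on the composition $u$ of the community.
That fluctuations can break a mean-field tie between fast and slow types is known for well-mixed
populations, see \citet{kogan}.

Condition \eqref{eq:C} says that, under this weak selection, the classical function
$\sum_i\delta_i^{-1}(u_i-u_i^*\log u_i)$ of Volterra and \citet{goh} decreases near the boundary of
$\Sigma$. We use it as an average Lyapunov function in the sense of \citet{hofbauer}, much as
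\citet{durrett02} does for systems with fast stirring. The spatial version of the function
contains $\log(k*u_i)$ in place of $\log u_i$, and this is the reason for taking $K$ to be a
convolution square. No monotonicity of the process is used. This is important, since the order
which makes the two-type process attractive has no counterpart for three or more types.

Section \ref{sec:prelim} constructs the process and identifies its limit as $M\to\infty$. In
Section \ref{sec:local} we derive $\sigma$ from the local equilibria of the limit, and in Section
\ref{sec:pers} we show that under \eqref{eq:C} no type can stay rare in the limit. Section
\ref{sec:block} contains the block construction which proves Theorem \ref{thm:crit}. In Section
\ref{sec:scales} we verify \eqref{eq:C} for $\delta_1\gg\dots\gg\delta_n$ and obtain Theorem
\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

In Sections \ref{sec:prelim} to \ref{sec:block} we assume \eqref{eq:C} and take
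$\beta_i=\lambda_i\delta_i$ with $\ep$ small. Unless we say otherwise, the positive constants
$c,C$, and those implied by $O(\cdot)$, depend only on $n,d,\lambda,(\delta_i),s$ and $u^*$. We write
$X_a(z)=\uno{\eta(z)=a}$, and $N_i(z)$ for the number of nearest neighbors of $z$ in state $i$. The
site is omitted when it is the origin.

\subsection{Graphical representation}\label{subsec:graph}

On the time line of each site $z$ we place independent Poisson processes of $i$-deaths, with rate
$\delta_i$, and of $i$-arrows from $y$ to $z$, with rate $\beta_ip(z-y)$. An $i$-death empties $z$ if
it is in state $i$. An $i$-arrow puts $z$ in state $i$ if $z$ is vacant and $y$ is in state $i$. We
regard all these marks as located at $z$. A \emph{backward path} moves down the time lines and
may cross arrows from head to tail, ignoring labels and deaths. If all backward paths from
$(z,T)$ stay in a set $D$, then $\eta_T(z)$ is determined by $\eta_0|_D$ and the marks located in
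$D$. Whether they stay in $D$ is also determined by those marks.

\subsection{The long range limit}

We write $kf$ and $Kf$ for convolutions in the space variable. We have
$k(x+y)\leq(1+|y|)^{d+1}k(x)$ and $ck\leq K\leq Ck$; the last bound holds because one of $|y|$ and
$|x-y|$ is at least $|x|/2$. Consequently, if $f=kg$ with $g\geq0$ bounded and not almost
everywhere zero, then
\begin{equation}\label{eq:harnack}
\Big|\log\frac{f(y)}{f(x)}\Big|\leq(d+1)\log(1+|x-y|),\qquad
cf\leq kf\leq Cf,\qquad cf\leq Kf\leq Cf.
\end{equation}

Let $\ch=\{h\in[0,\infty)^n:H\leq1\}$, where $H=h_1+\dots+h_n$. For $h\in\ch$ let $L_h$ be the
generator of the nearest neighbor system in which a site $z$ goes from 0 to $i$ at rate
$\beta_i(\theta h_i+\ep N_i(z))$ and from $i$ to 0 at rate $\delta_i$. By a \emph{solution} we mean a
measurable family $\nu=(\nu_{x,t})_{x\in\rr^d,t\geq0}$ of translation invariant probability measures
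on $\cx$ such that, for almost every $x$, every local function $f$ and every $t$,
\begin{equation}\label{eq:limit}
\nu_{x,t}(f)=\nu_{x,0}(f)+\int_0^t\nu_{x,t'}(L_{h(x,t')}f)\,dt'.
\end{equation}
Here
\[
u_a(x,t)=\nu_{x,t}(X_a),\qquad w_i=ku_i,\qquad h_i=Ku_i=kw_i.
\]
Pointwise statements about $\nu$ and $u$ are meant for almost every $x$. In particular,
\begin{equation}\label{eq:u}
\partial_tu_i=\beta_i\big(\theta u_0h_i+\ep\,\nu(X_0N_i)\big)-\delta_iu_i,
\qquad0\leq\nu(X_0N_i)\leq Nu_i.
\end{equation}
The next lemma is a mean-field limit in the spirit of \citet{swindle}. It does not require
uniqueness of solutions.

\begin{lem}\label{lem:limit}
Let $D,D'\subseteq\rr^d$ be cubes and $\alpha,T>0$. Suppose that every solution with
$\min_i\int_Du_i(x,0)\,dx\geq\alpha$ satisfies $\min_i\int_{D'}u_i(x,T)\,dx\geq2\alpha$. Then,
uniformly over configurations $\eta_0$ with at least $\alpha M^d$ individuals of each type in $MD$,
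the probability that $\eta_T$ has at least $\frac32\alpha M^d$ individuals of each type in $MD'$
tends to 1 as $M\to\infty$.
\end{lem}

\begin{proof}
Let $\Xi^M_t$ be the measure on $\rr^d\times\cx$ with mass $M^{-d}$ at each point
$(z/M,\eta_t(z+\cdot))$, $z\in\zz^d$, and let
$h^M_i(x,t)=M^{-d}\sum_zK(x-z/M)\uno{\eta_t(z)=i}$. For each fixed $y$ we have
$\sum_z|K_M(z+y)-M^{-d}K(z/M)|\to0$. Thus, for $\varphi\in C_c(\rr^d)$ and local $f$,
\begin{equation}\label{eq:dynkin}
\Xi^M_t(\varphi f)-\Xi^M_0(\varphi f)-\int_0^t\Xi^M_{t'}\big(\varphi\,L_{h^M(\cdot,t')}f\big)\,dt'
\end{equation}
differs by $o(1)$ from a martingale with variance of order $M^{-d}$. It therefore tends to 0 in
probability, locally uniformly in $t$ and uniformly in $\eta_0$.

Suppose that the conclusion fails. Then along a sequence $M\to\infty$ we can select one trajectory
for each $M$ which starts as in the statement and has fewer than $\frac32\alpha M^d$ individuals of
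some type in $MD'$ at time $T$, in such a way that \eqref{eq:dynkin} tends to 0 locally uniformly
for a countable dense family of pairs $(\varphi,f)$. The integral in \eqref{eq:dynkin} is Lipschitz
in $t$, uniformly in $M$, so along a subsequence $\Xi^M_t$ converges vaguely for every $t$. The limit
has Lebesgue measure as its first marginal and is invariant under shifts of the second
coordinate. Hence it has the form $dx\,\nu_{x,t}$ with $\nu_{x,t}$ translation invariant.

The functions $h^M_i(\cdot,t)$ are equicontinuous and converge to $Ku_i(\cdot,t)$, and $L_h$ is affine
in $h$. Passing to the limit in \eqref{eq:dynkin} shows that a version of $\nu$ is a solution. It
satisfies $\min_i\int_Du_i(x,0)\,dx\geq\alpha$ and $\min_i\int_{D'}u_i(x,T)\,dx\leq\frac32\alpha$,
which is a contradiction.
\end{proof}

\subsection{A priori bounds}

From now on we only consider solutions with $w_i(\cdot,0)>0$ for every $i$.

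\begin{lem}\label{lem:apriori}
We have $|\partial_t\log w_i|+|\partial_t\log h_i|\leq C$. Moreover, there are constants $c_0,C_1>0$
such that, for $t\geq1$, $u_0\geq c_0$ and
\begin{equation}\label{eq:ratio}
\frac{u_i(x,t)}{h_i(x,t)}\leq C_1+\frac{e^{-c_0(t-1)}}{h_i(x,1)},\qquad
K\big((u_i-C_1h_i)^+\big)\leq e^{-c_0(t-1)}h_i.
\end{equation}
\end{lem}

\begin{proof}
The first claim follows by applying $k$ and $K$ to \eqref{eq:u} and using \eqref{eq:harnack}. Since
$\partial_tu_0\geq c(1-u_0)-Cu_0$, we have $u_0\geq c$ for $t\geq1$. For such $t$, \eqref{eq:u} and
\eqref{eq:harnack} give $\partial_th_i\geq-(\delta_i-2c_0)h_i$ with a small constant $c_0$. If
$N\beta_i\ep\leq c_0$, they also give $\partial_tu_i\leq\beta_ih_i-(\delta_i-c_0)u_i$. Integrating the
last inequality, and using $h_i(x,t')\leq e^{(\delta_i-2c_0)(t-t')}h_i(x,t)$ for $1\leq t'\leq t$, we
get
\[
u_i(x,t)\leq\frac{\beta_i}{c_0}h_i(x,t)+e^{-(\delta_i-c_0)(t-1)}u_i(x,1).
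\]
Both bounds in \eqref{eq:ratio} follow, because
$e^{-(\delta_i-c_0)(t-1)}h_i(x,1)\leq e^{-c_0(t-1)}h_i(x,t)$.
\end{proof}

Define the \emph{fertility} of type $i$ by
\begin{equation}\label{eq:a}
a_i=\lambda_i\Big(\theta u_0+\ep\min\big\{\nu(X_0N_i)/h_i,\,2NC_1\big\}\Big).
\end{equation}
For $t\geq1$ we have $c\leq a_i\leq C$, and \eqref{eq:u} becomes
\begin{equation}\label{eq:ua}
\partial_tu_i=\delta_i(a_ih_i-u_i)+e_i,\qquad e_i\geq0,\qquad Ke_i\leq Ce^{-c_0t}h_i.
\end{equation}
Wherever $u_i\leq2C_1h_i$, the truncation in \eqref{eq:a} has no effect and $e_i=0$.

\section{Local equilibrium}\label{sec:local}

Consider $L_h$ on the torus $(\zz/12\zz)^d$. The empty configuration is accessible from every
state, so there is a unique stationary distribution $\mu_h$. It is invariant under the symmetries
of the torus and, by Cramer's rule, it is smooth in $(h,\ep)$ up to the boundary of
$\ch\times[0,\ep_0]$, for some $\ep_0>0$. Type $i$ is absent under $\mu_h$ when $h_i=0$. Hence
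$\mu_h(f)/h_i$ is also smooth whenever $f$ vanishes on the configurations without type $i$. Put
\begin{equation}\label{eq:AB}
B(h)=\mu_h(X_0),\qquad
A_i(h)=\frac{\mu_h(X_i)}{h_i}=\lambda_i\Big(\theta B(h)+\ep\,\frac{\mu_h(X_0N_i)}{h_i}\Big),
\end{equation}
where the last equality is $\mu_h(L_hX_i)=0$.

\begin{prop}\label{prop:static}
There are a number $\rho_\ep=\rho+O(\ep)$ and a bounded function $\omega$ on $\Sigma$ such that,
uniformly in $u\in\Sigma$,
\[
A_i(\rho_\ep u/\rho)=1+\ep^4\big[\kappa(s_i+\sigma_i(u))+\omega(u)\big]+O(\ep^5).
\]
In particular $B(\rho_\ep u/\rho)=v_\ep+O(\ep^4)$, where $v_\ep=1-\rho_\ep$.
\end{prop}

For the proof, let $\mu$ be the stationary distribution on the torus when the birth rates are
$\delta_i(g_i+\tau N_i(x))$ and the death rates are $\delta_i$, where $g_i>0$ and $\tau$ is small. For
neighbors $x,y$ let $q_a=\mu(\eta(y)=a\mid\eta(x)=0)$. Define the symmetric matrix $\gamma$ by
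\[
\frac1{N(N-1)}\sum_{y\neq z}\mu\big(\eta(y)=a,\,\eta(z)=b\mid\eta(x)=0\big)=q_aq_b(1+\gamma_{ab}),
\]
where $y$ and $z$ range over the neighbors of $x$.

\begin{lem}\label{lem:three}
As $\tau\to0$ we have $\gamma_{ab}=O(\tau^2)$, locally uniformly in $g\in(0,\infty)^n$. If
$g=\lambda u+O(\tau)$ for a fixed $u\in\Sigma$ with positive coordinates, then
\[
\gamma_{i0}=v^2\tau^2\big(\Gamma_i(u)+\bar\gamma\big)+O(\tau^3),\qquad1\leq i\leq n,
\]
where $\bar\gamma$ does not depend on $i$. The implied constant may depend on $u$.
\end{lem}

\begin{proof}
Put $g_0=1$. When $\tau=0$ the sites are independent reversible chains with stationary law
$\bar u_a=g_a/\sum_bg_b$; write $\pi_t$ for their transition probabilities. Let
$J(a,b)=\uno{a=b\neq0}/g_a$ and consider the Gibbs measure
\[
\mu^\circ(\eta)\propto\prod_xg_{\eta(x)}\prod_{\{x,y\}\text{ edge}}\big(1+\tau J(\eta(x),\eta(y))\big).
\]
It is reversible for the death rates $\delta_i$ and the birth rates
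$\delta_ig_i(1+\tau/g_i)^{N_i(x)}$. Our birth rates are obtained from these by adding
$-\tau^2\delta_ig_i^{-1}\binom{N_i(x)}2+O(\tau^3)$. The adjoint of the coefficient of $\tau^2$ in this
perturbation, with respect to the product measure, maps the constant 1 to
\[
\sum_x\sum_{j=1}^ng_j^{-2}\binom{N_j(x)}2\,\delta_j\big(g_jX_0(x)-X_j(x)\big).
\]
Therefore $\mu=(1+\tau^2F+O(\tau^3))\mu^\circ$, where $F$ is obtained by applying the product semigroup
to this function and integrating in time:
\begin{equation}\label{eq:F}
F=\sum_x\sum_{\{y,z\}}\sum_{j=1}^ng_j^{-2}
\int_0^\infty\pi_t(\eta(y),j)\,\pi_t(\eta(z),j)\,\partial_t\pi_t(\eta(x),j)\,dt.
\end{equation}
The middle sum runs over unordered pairs of distinct neighbors of $x$.

Now fix $x$ and two distinct neighbors $y,z$, condition on $\eta(x)=0$, and sum over the remaining
sites. The resulting law of $(\eta(y),\eta(z))$ has the form
$f(a)\tilde f(b)(1+\tau^2W(a,b)+O(\tau^3))$, where terms which depend on only one of $a,b$ are absorbed
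in $f$ and $\tilde f$. Its ratio to the product of its marginals is
$1+\tau^2\overline W(a,b)+O(\tau^3)$, where $\overline W$ is $W$ centered under $\bar u$ in each
variable. There are two contributions to $W$.

The first comes from $\mu^\circ$, and is present only if $y$ and $z$ have a common neighbor other than
$x$. It equals $W^\circ(a,b)=\operatorname{Cov}_{\bar u}(J(a,\cdot),J(b,\cdot))$. Since $W^\circ(i,0)=0$
and $\sum_b\bar u_bW^\circ(i,b)=\bar u_0^3$, its contribution to $\overline W(i,0)$ is the same for all
$i\geq1$.

The second comes from \eqref{eq:F}. Each term there has mean zero in its central variable, and $y$
and $z$ are not adjacent. So the only term which survives the summation and depends on both $a$ and
$b$ is the one indexed by $x$ and $\{y,z\}$. Its contribution to $\overline W(i,0)$ is
\[
\sum_{j=1}^ng_j^{-2}\int_0^\infty(\pi_t(i,j)-\bar u_j)(\pi_t(0,j)-\bar u_j)\,\partial_t\pi_t(0,j)\,dt.
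\]
This expression is smooth in $g$. For $g=\lambda u$ we have $\bar u=(v,u)$, and
$\pi_t(0,j)=u_jb_j(t)$ by reversibility. The expression is then $v^2\Gamma_i(u)$ plus a term which does
not depend on $i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:static}]
First fix $h$ with positive coordinates and let the implied constants depend on $h$. Take
$g_i=\lambda_i\theta h_i$ and $\tau=\lambda\ep$. Then $\mu_h=\mu+O(\ep^5)$, so we may compute $A_i$ and
$B$ using $\mu$. For neighbors $x,y$, the net probability flux of the transition $0\to i$ at $x$ while
$y$ is in state $b$ is
\[
\Phi_{ib}=\delta_i\Big(Bq_b\big[g_i+\tau\uno{b=i}+(N-1)\tau q_i(1+\gamma_{ib})\big]
-\mu(\eta(x)=i,\,\eta(y)=b)\Big).
\]
Stationarity and symmetry give $\sum_{b=0}^n\Phi_{ib}=0$, and $\Phi_{ij}+\Phi_{ji}=0$ for $i,j\geq1$.
Write $t_i=g_i/q_i$. Since $\gamma$ is symmetric,
$\Phi_{ij}/\delta_i-\Phi_{ji}/\delta_j=Bq_iq_j(t_i-t_j)$. Hence
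\[
\Phi_{ij}=\frac{\delta_i\delta_j}{\delta_i+\delta_j}Bq_iq_j(t_i-t_j),\qquad
\Phi_{i0}=\delta_iBq_i\big[q_0t_i+(N-1)\tau q_0(1+\gamma_{i0})-1\big].
\]
Define $\tilde\sigma_i$ by
\begin{equation}\label{eq:ti}
t_i=1/q_0-(N-1)\tau(1+\tilde\sigma_i).
\end{equation}
The relation $\sum_b\Phi_{ib}=0$ then reads
\begin{equation}\label{eq:tsigma}
q_0(\tilde\sigma_i-\gamma_{i0})+\sum_{j=1}^n\frac{\delta_j}{\delta_i+\delta_j}\,q_j
(\tilde\sigma_i-\tilde\sigma_j)=0,
\end{equation}
so $\tilde\sigma_i=O(\ep^2)$ by Lemma \ref{lem:three}. The balance of births and deaths at one site
gives
\begin{equation}\label{eq:one}
A_i=\lambda_i\theta B\,(1+N\tau/t_i),\qquad 1/B=1+\sum_ig_i+N\tau(1-q_0).
\end{equation}

By \eqref{eq:ti},
\[
1-q_0=\sum_i\frac{g_i}{t_i}=\frac{\lambda\theta Hq_0}{1-(N-1)\tau q_0}+O(\ep^3).
\]
By the implicit function theorem, $q_0$ agrees up to $O(\ep^3)$ with a smooth function of $(H,\ep)$.
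The same is then true of $t_i$, with a function which does not depend on $i$. Both are multiplied by
$\tau$ in \eqref{eq:one}, so
\[
A_i(h)=A(H,\ep)+O(\ep^4)
\]
for a smooth function $A$ with $A(H,0)=\lambda/(1+\lambda H)$. This holds for a dense set of $h$, and
$A_i$ is smooth. By Taylor's formula, $A_i(h)=A(H,\ep)+\ep^4R_i(h,\ep)$ with $R_i$ smooth on all of
$\ch\times[0,\ep_0]$.

Next take $h=u\in\Sigma$ with positive coordinates. Then $B$ and $q_0$ are $v+O(\ep)$, and
$q_j=u_j+O(\ep)$. Since $v\tau=\ep$, Lemma \ref{lem:three} and a comparison of \eqref{eq:tsigma} with
\eqref{eq:sigma} give $\tilde\sigma_i=\ep^2(\sigma_i(u)+\bar\gamma)+O(\ep^3)$. Inserting this in
\eqref{eq:ti} and \eqref{eq:one}, we find
\[
R_i(u,0)-R_j(u,0)=\kappa\big(s_i+\sigma_i(u)-s_j-\sigma_j(u)\big).
\]
By continuity this holds on all of $\Sigma$, so $\omega(u)=R_i(u,0)-\kappa(s_i+\sigma_i(u))$ does not
depend on $i$. Finally, $A(\rho,0)=1$ and $\partial_HA(\rho,0)\neq0$, so there is
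$\rho_\ep=\rho+O(\ep)$ with $A(\rho_\ep,\ep)=1$. This proves the expansion. The claim about $B$ follows
from $B=1-\sum_ih_iA_i$.
\end{proof}

\section{Persistence in the long range limit}\label{sec:pers}

The goal of this section is the following lower bound. It makes no assumption on the solution far
from $x$.

\begin{prop}\label{prop:pers}
For every small $\ep>0$ there is an $\alpha_0>0$ with the following property. For each $\alpha'>0$
there is a $T>0$ such that, for every solution and every $x$,
\[
\min_iw_i(x,0)\geq\alpha'\quad\Longrightarrow\quad\min_iw_i(x,T)\geq\alpha_0.
\]
\end{prop}

Given $m\geq1$ and $t_0\geq m$, let $Q=[-m,m]^d\times[t_0,t_0+m]$ and write $\av{\cdot}$ for the average
over $Q$. Let $u_i^\ep=\rho_\ep u_i^*/\rho$.

\begin{prop}\label{prop:growth}
For every small $\ep>0$ there is an $m$ such that the following holds for all solutions and all
$t_0\geq m$. If
\begin{equation}\label{eq:hyp}
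\max_i\frac{u_i}{h_i}\leq2C_1\quad\text{and}\quad\min_ih_i\leq\frac1m\qquad\text{on }Q,
\end{equation}
then $\sum_i\delta_i^{-1}u_i^\ep\av{\partial_t\log w_i}\geq c\ep^4$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:pers}]
Take $x=0$, and let $V(t)$ be the average of $\sum_i\delta_i^{-1}u_i^\ep\log w_i(\cdot,t)$ over
$[-m,m]^d$. By \eqref{eq:harnack} and Lemma \ref{lem:apriori}, there is a $t_1\geq m$, depending on
$\alpha'$ and $m$, such that the first condition in \eqref{eq:hyp} holds whenever $t_0\geq t_1$. For the
same reasons there is a $V_0$, depending on $m$ but not on $\alpha'$, such that the second condition
holds whenever $V(t_0)\leq-V_0$. Since $|V'|\leq C$, Proposition \ref{prop:growth} yields
\[
V(t+m)\geq\min\{V(t)+c\ep^4m,\,-V_0-Cm\},\qquad t\geq t_1.
\]
Also, $V(t_1)$ is bounded below in terms of $\alpha'$ and $m$. Hence $V(T)\geq-V_0-Cm$ at a time $T$
which does not depend on the solution. As $w_i\leq1$ and $u_i^\ep>0$ for all $i$, this and
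\eqref{eq:harnack} bound each $w_i(0,T)$ from below, independently of $\alpha'$.
\end{proof}

The rest of the section proves Proposition \ref{prop:growth}, and we assume \eqref{eq:hyp} throughout.
The difficulty is that the gain is of order $\ep^4$, while local dispersal perturbs the equations at
order $\ep$. We will show that the part of this perturbation which is linear in the distance from
equilibrium averages out.

\subsection{Dissipation}

We write $o(1)$ for terms which tend to 0 as $m\to\infty$, uniformly in the solution and in $t_0$.
Finitely many such terms occur, and we choose $m$ so large that all of them are at most $\ep^5$ in
absolute value. If $f$ is bounded on $Q$, then $\av{\partial_tf}=o(1)$. If
$|f(x,y)|\leq Ck(x-y)\log(2+|x-y|)$ for all $x,y$, then
\begin{equation}\label{eq:swap}
\av{\int f(x,y)\,dy}=\av{\int f(y,x)\,dy}+o(1),
\end{equation}
because only pairs with exactly one point in $[-m,m]^d$ contribute to the difference. In particular,
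on bounded functions, $k$ and $K$ are symmetric and preserve averages up to $o(1)$.

We use a strong and a weak seminorm,
\[
\|f\|=\av{|f|^2}^{1/2},\qquad[f]=\sup_\varphi\big|\av{\varphi(h)f}\big|,
\]
where $\varphi$ ranges over the 1-Lipschitz functions from $\ch$ to $[-1,1]$. Multiplication by a
Lipschitz function of $h$ is a bounded operation for $[\,\cdot\,]$. Let $\psi(r)=r-1-\log r\geq0$. For
$r>0$ and bounded $\zeta$ we have the elementary inequalities
\begin{equation}\label{eq:psi}
(r-1)^2\leq2(1+r)\psi(r),\qquad\big(|r-1|+|\log r|\big)|\zeta|\leq C\big(\psi(r)+\zeta^2\big).
\end{equation}
Define
\[
I(f)=\av{\int k(x-y)\,\psi\Big(\frac{f(y)}{f(x)}\Big)dy},\qquad
\cd=\ep^4+\|ku_0-v_\ep\|^2+\sum_iI(w_i),
\]
and
\[
P=Ku_0-v_\ep=\rho_\ep-H,\qquad Y_i=\partial_t\log h_i,\qquad r_i=\frac{h_i(y)}{h_i(x)}.
\]
We abbreviate $\int K(x-y)f(x,y)\,dy$ to $\int Kf$.

\begin{lem}\label{lem:space}
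Each of the following quantities is at most $C\cd$:
\[
\|P\|^2,\quad\av{\int K\psi(r_i)},\quad\Big\|\int K|r_i-1|\Big\|^2,\quad
\av{\int K|h(y)-h(x)|^2},\quad\Big[\int K(r_i-1)\Big].
\]
\end{lem}

\begin{proof}
The first bound is Jensen's inequality. Let $f$ be $w_i$ or $h_i$, and let $r=f(y)/f(x)$. Since
$\log r$ is antisymmetric, \eqref{eq:harnack} and \eqref{eq:swap} give
\[
\av{kf/f-1}=I(f)+o(1),\qquad\av{Kf/f-1}\leq CI(f)+o(1).
\]
By the Cauchy--Schwarz inequality, \eqref{eq:psi} and \eqref{eq:harnack}, we also have
$\|\int K|r-1|\|^2\leq CI(f)$, and the same with $k$ in place of $K$.

The functions $f_1=kw_i/w_i$ and $f_2=Kw_i/w_i$ lie in $[c,C]$, so
\[
\frac{kh_i}{h_i}-1=\frac{f_2}{f_1}-1=(f_2-1)-(f_1-1)+O\big((f_1-1)^2+(f_2-1)^2\big).
\]
Averaging gives $I(h_i)\leq CI(w_i)+o(1)$, which proves the second and third bounds. The fourth follows
from $|h_i(y)-h_i(x)|\leq2|r_i-1|/(1+r_i)$ and \eqref{eq:psi}. For the last one write
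$r_i-1=\psi(r_i)+\log r_i$. By \eqref{eq:swap},
\[
\av{\varphi(h)\int K\log r_i}=\frac12\av{\int K\big(\varphi(h(x))-\varphi(h(y))\big)\log r_i}+o(1),
\]
and this is $O(\cd)$ by \eqref{eq:psi} and the second and fourth bounds.
\end{proof}

\subsection{Distance from local equilibrium}

For $1\leq j\leq5$ we regard $\Lambda_j=\{-j,\dots,j\}^d$ as a subset of both $\zz^d$ and the torus. Let
$\zeta^j(x,t)$ be the difference between the marginals of $\nu_{x,t}$ and $\mu_{h(x,t)}$ on $\Lambda_j$. It
is a vector indexed by the configurations in $\Lambda_j$, and its entries sum to zero. Let $\Omega_i$ be
the set of those configurations which contain type $i$, and put
\[
Z^j=\big(\zeta^j,\ h_1^{-1}\zeta^j|_{\Omega_1},\dots,\ h_n^{-1}\zeta^j|_{\Omega_n}\big).
\]
Since $\nu(\Omega_i)\leq|\Lambda_j|u_i$, \eqref{eq:hyp} implies that $|Z^j|\leq C$ on $Q$.

\begin{lem}\label{lem:Z}
$\|Z^1\|\leq C(\|Y\|+\ep^4)$ and $[Z^1]\leq C([Y]+\|Y\|^2+\ep^4)$.
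\end{lem}

\begin{proof}
Write $L_h=L_h^0+\ep L^1$, where $\ep L^1$ contains the births from nearest neighbors. If $f$ is the
indicator of a configuration in $\Lambda_j$ with $j\leq4$, then $\mu_h(L_hf)=0$, so
\[
\partial_t\zeta^j(f)=\zeta^j(L_h^0f)+\ep\,\zeta^{j+1}(L^1f)-\partial_t\mu_h(f).
\]
Suppose that the configuration lies in $\Omega_i$. The transitions of $L^0_h$ which enter $\Omega_i$ have
rate $\beta_i\theta h_i$, the function $L^1f$ vanishes unless type $i$ is present in $\Lambda_{j+1}$, and
$\mu_h(f)/h_i$ is smooth. We may therefore divide the equation by $h_i$. Using $\partial_th_l=h_lY_l$, we
obtain
\begin{equation}\label{eq:Z}
\partial_tZ^j=\mathcal A(h)Z^j+\mathcal B(h)Y+\ep\,\mathcal CZ^{j+1}+O(|Y||Z^j|),
\end{equation}
with matrices $\mathcal A,\mathcal B,\mathcal C$ which depend on $j$ and are smooth in $(h,\ep)$.

The matrix $\mathcal A$ is block triangular. Its first diagonal block is $L^0_h$ acting on measures of
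total mass zero, and the others are $L^0_h$ killed on leaving $\Omega_i$. Since the empty configuration is
accessible from every state, all eigenvalues of $\mathcal A$ have negative real part. Hence
$\mathcal A^{-1}$ and $\mathcal S=\int_0^\infty e^{t\mathcal A^{\mathsf T}}e^{t\mathcal A}\,dt$ are smooth on
the compact set $\ch\times[0,\ep_0]$, and $\mathcal A^{\mathsf T}\mathcal S+\mathcal S\mathcal A=-\mathrm{Id}$.

Averaging $\partial_t(Z^j\cdot\mathcal S(h)Z^j)$ over $Q$, and using $|Z^j|\leq C$, gives
\[
\|Z^j\|\leq C\|Y\|+C\ep\|Z^{j+1}\|+o(1).
\]
Thus $\|Z^j\|\leq C(\|Y\|+\ep^{5-j})$. Next multiply \eqref{eq:Z} by $\varphi(h)\mathcal A(h)^{-1}$, average,
and integrate the left side by parts in time. This gives
\[
[Z^j]\leq C[Y]+C\ep[Z^{j+1}]+C\|Y\|\,\|Z^j\|+o(1).
\]
Combining these inequalities for $j=1,\dots,4$ with $[Z^5]\leq C$ proves the second claim.
\end{proof}

\subsection{The growth estimate}

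Define $\xi_i$ by
\begin{equation}\label{eq:xi}
a_i-1=\lambda(u_0-v_\ep)+\ep\xi_i.
\end{equation}
By \eqref{eq:a}, $|\xi_i|\leq C$ everywhere. On $Q$, a comparison of \eqref{eq:a} with \eqref{eq:AB} shows
that $\xi_i=G_i(h)+\ell_i(Z^1)$, where $\ell_i$ is a linear form with bounded constant coefficients and
\[
\ep G_i(h)=A_i(h)-1-\lambda(B(h)-v_\ep).
\]
Since $A_i-\lambda B$ vanishes at $\ep=0$ and $\lambda v_\ep=1+O(\ep)$, the $C^2$ norm of $G_i$ is bounded
uniformly in $\ep$. Let $\hat h=\rho h/H\in\Sigma$. We expand $G_i$ around $\rho_\ep\hat h/\rho=h+Ph/H$ and
apply Proposition \ref{prop:static}. The result is that, on $Q$,
\begin{equation}\label{eq:xiexp}
\xi_i=\ep^3\big[\kappa(s_i+\sigma_i(\hat h))+\tilde\omega\big]+\varphi_i(h)P+\ell_i(Z^1)+O(P^2+\ep^4),
\end{equation}
where $\tilde\omega$ is bounded and does not depend on $i$, and $\varphi_i$ is bounded and Lipschitz uniformly
in $\ep$. (If $H<\rho/2$ then $P\geq\rho/4$ and every bounded term is $O(P^2)$, so in that region $\varphi_i$
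may be replaced by any bounded Lipschitz extension.) In the same way,
\begin{equation}\label{eq:u0}
|u_0-v_\ep|\leq C(|P|+|Z^1|+\ep^4)\qquad\text{on }Q.
\end{equation}

\begin{lem}\label{lem:weak}
$[P]+[Z^1]\leq C\cd$.
\end{lem}

\begin{proof}
Applying $K$ to \eqref{eq:ua} and recalling that $t_0\geq m$, we get
\begin{equation}\label{eq:Y}
Y_i/\delta_i=\lambda P+\ep K\xi_i+T_i+o(1),\qquad T_i=\int K\,a_i(y)(r_i-1).
\end{equation}

We begin with the strong seminorm. Lemma \ref{lem:space} gives $\|P\|+\|T_i\|\leq C\sqrt\cd$, and then
\eqref{eq:xiexp} gives $\|\xi\|\leq C(\sqrt\cd+\|Z^1\|)$. Thus $\|Y\|\leq C\sqrt\cd+C\ep\|Z^1\|$. For small $\ep$,
Lemma \ref{lem:Z}, \eqref{eq:xi} and \eqref{eq:u0} now imply that
\begin{equation}\label{eq:strong}
\|Y\|+\|Z^1\|+\|\xi\|+\|a_i-1\|\leq C\sqrt\cd.
\end{equation}

We turn to the weak seminorm. Write $T_i=\int K(r_i-1)+\int K(a_i(y)-1)(r_i-1)$. By Lemma \ref{lem:space},
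\eqref{eq:psi} and \eqref{eq:strong}, $[T_i]\leq C\cd$. Moreover,
$\av{\varphi(h)K\xi_i}=\av{\xi_iK\varphi(h)}+o(1)$ and $\|K\varphi(h)-\varphi(h)\|\leq C\sqrt\cd$, so
$[K\xi_i]\leq[\xi_i]+C\cd$. Let
\[
\mathcal E=\cd+\ep\big([P]+[Z^1]\big).
\]
By \eqref{eq:xiexp} we have $\ep[\xi_i]\leq C\mathcal E$, and therefore \eqref{eq:Y} gives
\begin{equation}\label{eq:YP}
[Y_i-\lambda\delta_iP]\leq C\mathcal E.
\end{equation}
Now $\sum_ih_iY_i=-\partial_tP$, and an integration by parts in time shows that
$[\partial_tP]\leq C\|P\|\,\|Y\|+o(1)\leq C\cd$. Hence $[\bar\delta P]\leq C\mathcal E$, where
$\bar\delta=\sum_i\delta_ih_i$. Let $c_1=\frac\rho2\min_i\delta_i$. If $\bar\delta<c_1$ then $P\geq\rho/4$, so
\[
P=\frac{\bar\delta P}{\max\{\bar\delta,c_1\}}+O(P^2).
\]
It follows that $[P]\leq C\mathcal E$. By \eqref{eq:YP}, $[Y]\leq C\mathcal E$, and by Lemma \ref{lem:Z} and
\eqref{eq:strong}, $[Z^1]\leq C\mathcal E$. For small $\ep$ the second term of $\mathcal E$ can be absorbed.
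\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:growth}]
Applying $k$ to \eqref{eq:ua} and using $h_i=kw_i$, we get
\[
\frac{\partial_t\log w_i}{\delta_i}\geq\int k_i(x,y)\frac{w_i(y)}{w_i(x)}\,dy-1,\qquad
k_i(x,y)=\int k(x-z)a_i(z)k(z-y)\,dz.
\]
The kernel $k_i$ is symmetric, it lies between $ck(x-y)$ and $Ck(x-y)$, and its integral in $y$ is $ka_i$.
Writing the ratio $r=w_i(y)/w_i(x)$ as $1+\psi(r)+\log r$ and using \eqref{eq:swap}, we obtain
\[
\delta_i^{-1}\av{\partial_t\log w_i}\geq\av{a_i-1}+cI(w_i)+o(1).
\]
On the other hand $e_i=0$ on $Q$ and $\av{u_i}=\av{h_i}+o(1)$, so averaging \eqref{eq:ua} gives
$\av{h_i(a_i-1)}=o(1)$. Therefore
\begin{equation}\label{eq:goh}
\sum_i\frac{u_i^\ep}{\delta_i}\av{\partial_t\log w_i}
\geq\sum_i\av{(u_i^\ep-h_i)(a_i-1)}+c\sum_iI(w_i)+o(1).
\end{equation}

We insert \eqref{eq:xi} in the first sum on the right. Since $\sum_i(u_i^\ep-h_i)=P$, the first term of
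\eqref{eq:xi} contributes
\[
\lambda\av{(u_0-v_\ep)K(u_0-v_\ep)}=\lambda\|ku_0-v_\ep\|^2+o(1).
\]
For the second term we use \eqref{eq:xiexp} and Lemma \ref{lem:weak}. Since
$u^\ep-h=u^*-\hat h+O(\ep+|P|)$ and $\ep^4|P|\leq\ep(\ep^4+P^2)$, its contribution is
\[
\kappa\ep^4\av{\Psi(\hat h)}+O(\ep\cd).
\]
By \eqref{eq:hyp}, at every point of $Q$ either $\min_i\hat h_i\leq2/m$ or $P\geq\rho/4$. If $m$ is large,
\eqref{eq:C} and the continuity of $\Psi$ thus give $\Psi(\hat h)\geq c-CP^2$ on $Q$. Altogether, the right
side of \eqref{eq:goh} is at least $c\cd-C\ep\cd$. As $\cd\geq\ep^4$, this proves the proposition for small
$\ep$.
\end{proof}

\section{Block construction}\label{sec:block}

We now compare the process with oriented percolation, following the method of \citet{bramsonDurrett}; see
also \citet{durrett95}. In this section $\ep$ is fixed, and constants may depend on it.

Take $\alpha_0$ from Proposition \ref{prop:pers}. Choose an integer $R$ such that $k$ has mass at most
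$\alpha_0/2$ outside $[-R,R]^d$, and let $\alpha=\min\{\alpha_0/(4k(0)),1/n\}$. For $j\in\zz$ let
$x_j=(2Rj,0,\dots,0)$ and $D_j=x_j+[-R,R]^d$. A configuration is \emph{good at $j$} if it has at least
$\alpha M^d$ individuals of each type in $MD_j$.

\begin{lem}\label{lem:block}
There are $T$ and $L$, not depending on $M$, with the following property. For each $\eta_0$ which is good at
0 there is an event $G(\eta_0)$, determined by the restrictions of $\eta_0$ and of the marks up to time $T$
to $[-LM,LM]^d$, on which $\eta_T$ is good at $-1$ and at $1$. Moreover,
$\inf_{\eta_0}\pp(G(\eta_0))\to1$ as $M\to\infty$.
\end{lem}

\begin{proof}
If a solution has $\int_{D_0}u_i(x,0)\,dx\geq\alpha$ for all $i$, then
$w_i(x_{\pm1},0)\geq\alpha':=\alpha\min_{[-3R,3R]^d}k$. With $T$ as in Proposition \ref{prop:pers} we get
$w_i(x_{\pm1},T)\geq\alpha_0$, and hence $\int_{D_{\pm1}}u_i(x,T)\,dx\geq2\alpha$. By Lemma \ref{lem:limit}, with
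probability tending to 1 uniformly in $\eta_0$, each of $MD_{-1}$ and $MD_1$ contains at least
$\frac32\alpha M^d$ individuals of each type at time $T$.

Call $z\in MD_{-1}\cup MD_1$ \emph{exposed} if some backward path from $(z,T)$ leaves $[-LM,LM]^d$, and let $S$
be the number of exposed sites. Put $\beta=\sum_i\beta_i$. By counting paths, the probability that $z$ is
exposed is at most $e^{\beta T}$ times the probability that a rate $\beta$ random walk with steps $p$, started
at $z$, leaves this cube by time $T$. The laws of the steps divided by $M$ are tight. So we can fix $L$ such
that $\ee S\leq\alpha M^d/4$ for all large $M$.

The variable $S$ depends only on the arrows located in the cube. Adding an arrow changes $S$ by at most the
number of sites which can be reached forward in time from its head, and this number is dominated by a rate
$\beta$ Yule process at time $T$. The Poincar\'e inequality for Poisson processes
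\citep[Chapter 18]{lastPenrose} bounds the variance by the expected squared change caused by one added point,
integrated against the intensity. It gives $\operatorname{Var}S=O(M^d)$, so $\pp(S>\alpha M^d/2)\to0$.

We can now take $G(\eta_0)$ to be the event that, at time $T$, each of $MD_{-1}$ and $MD_1$ contains at least
$\alpha M^d$ sites of each type which are not exposed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
We use two standard facts. First, for independent oriented site percolation on
$\{(j,l):l\geq0,\ j+l\text{ even}\}$ with a density $q<1$ close enough to 1, the probability of an open path
from $(0,0)$ to $(0,2l)$ is bounded away from 0 \citep{durrett84}. Second, for each range of dependence there
is a $\gamma>0$ such that every family of indicators indexed by $\zz$, with that range and with means at least
$1-\gamma$, dominates an independent family of density $q$ \citep{LSS}.

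Take $\gamma$ corresponding to the range $L$. Fix $M$ so large that $\inf_{\eta_0}\pp(G(\eta_0))>1-\gamma$, and
that $M^2$ exceeds both $n$ and the diameter of $MD_0$. There are finitely many events $G(\eta_0)$, and they
involve finitely many Poisson processes on a bounded time interval. Thus the strict inequality persists for all
rates in a neighborhood of $(\lambda_i\delta_i,\delta_i)_{i\leq n}$. We fix any such rates.

Declare $(j,l)$ closed if $\eta_{lT}$ is good at $j$ and the corresponding translate of the event $G$ fails, and
open otherwise. Given the history up to time $lT$, the sites of level $l$ are $L$-dependent, and each is open
with probability at least $1-\gamma$. Applying the second fact level by level, the open sites dominate
independent percolation of density $q$. Goodness propagates along open paths, so $\pp(\eta_{2lT}\text{ is good
at }0)$ is bounded away from 0, uniformly in $l$ and in $\eta_0$ good at 0.

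Now let $\eta_0$ be any configuration containing all types. It can be made good at 0 by finitely many births and
deaths. Indeed, keep one individual of each type and empty the rest of a large cube. Each survivor can be moved
past the others into $MD_0$ by births followed by deaths of the parents, and can then fill its share of $MD_0$.
So $\eta_1$ is good at 0 with positive probability. Any $n$ given individuals all survive for a time $2T$ with a
fixed positive probability, and we conclude that
\begin{equation}\label{eq:present}
\inf_{t\geq1}\pp(\text{all types are present in $MD_0$ at time $t$})>0.
\end{equation}
A type which has disappeared never returns. Also, a type present in $MD_0$ occupies the origin one time unit
later with probability bounded away from 0. Thus \eqref{eq:present} implies (i).

For (ii), start from the uniform product measure, for which \eqref{eq:present} also holds. The process is
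Feller, so any limit point $\mu$ of the Ces\`aro averages of its laws is stationary
\citep[Proposition I.1.8]{liggett}. It is translation invariant, and by \eqref{eq:present} it gives positive mass
to the set of configurations containing all types. The complement of this set is absorbing. By stationarity the
set itself is then almost surely never left, so $\mu$ conditioned on it is stationary and translation invariant.
Under a translation invariant measure, a type which is present almost surely occupies infinitely many sites.
\end{proof}

\section{Separated time scales}\label{sec:scales}

It remains to find death rates for which \eqref{eq:C} holds. We take $\delta_i=r^{-i}$ with $r$ large. For
$u\in\Sigma$ put $u_0=v$ and
\[
U_i=u_0+u_1+\dots+u_i,\qquad y_i=1/U_i.
\]
Thus $U_i$ is the fraction of space which is not blocked by types slower than $i$, and
$\lambda=y_0\geq y_1\geq\dots\geq y_n=1$.

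\begin{lem}\label{lem:formula}
As $r\to\infty$, $\sigma$ converges uniformly on $\Sigma$ to a function $\sigma^\infty$ which satisfies
$\sigma^\infty_{i+1}-\sigma^\infty_i=F_i/(6\lambda^2)$ for $1\leq i<n$, where
\[
F_i=y_i^2\,(y_{i-1}-y_{i+1})\,(\lambda+3-y_{i-1}-y_i-y_{i+1}).
\]
\end{lem}

\begin{proof}
Let $\mathcal Q$ be the generator of $\pi_t$. Its resolvent is
\[
(\zeta-\mathcal Q)^{-1}(a,b)=\frac{\uno{a=b\neq0}}{\zeta+\delta_a}
+\frac{\phi_a\phi_bu_b}{\zeta\sum_{j=0}^n\phi_ju_j},\qquad\phi_0=1,\quad\phi_i=\frac{\delta_i}{\zeta+\delta_i}.
\]
Let $E_l$ be the stochastic matrix with $E_l(a,b)=u_by_l$ for $a,b\leq l$ and $E_l(a,a)=1$ for $a>l$. Fix a circle
in the open left half-plane, centered on the real axis, which surrounds $[-\lambda,-1]$. Substituting
$\zeta=\delta_lz$, we see that for $1\leq l\leq n$,
\[
(z-\mathcal Q/\delta_l)^{-1}\longrightarrow\frac{E_l}z+\frac{E_{l-1}-E_l}{z+U_l/U_{l-1}},
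\]
uniformly in $u\in\Sigma$ and in $z$ on the circle. Here $1\leq U_l/U_{l-1}\leq\lambda$, and $E_{l-1}-E_l$ has trace
one. Integrating over the circle shows that, for large $r$, $\mathcal Q$ has a simple real eigenvalue $-\chi_l$ with
$c\delta_l\leq\chi_l\leq C\delta_l$, where $c$ and $C$ depend only on $\lambda$. Its spectral projection $\Pi_l$
converges uniformly to $E_{l-1}-E_l$. Together with 0 these are all the eigenvalues, so
\[
\pi_t=E_n+\sum_{l=1}^ne^{-\chi_lt}\,\Pi_l.
\]

It follows that $\Gamma_i$ is a polynomial in the entries of these matrices and in the numbers
$\chi_l/(\chi_l+\chi_{l'}+\chi_{l''})$, where we allow $\chi_{n+1}=0$ for $l'$ and $l''$. Such a number tends to 0
if $l>\min\{l',l''\}$, and to $1/(1+\uno{l'=l}+\uno{l''=l})$ otherwise. These are the values obtained when the
variables $e^{-\chi_1t},\dots,e^{-\chi_nt}$ decrease from 1 to 0 one after the other. Hence $\Gamma_i$ converges
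uniformly to the line integral $\Gamma^\infty_i=\sum_j\int\pi(i,j)(b_j-1)\,db_j$, taken as $\pi$ runs along the
polygonal path $E_0,E_1,\dots,E_n$.

On the $l$-th segment $\pi=(1-t)E_{l-1}+tE_l$ with $0\leq t\leq1$. There $b_j=(1-t)y_{l-1}+ty_l$ for $j<l$,
$b_l=ty_l$, and $b_j=0$ for $j>l$. Only the segments $i$ and $i+1$ contribute to
$\Gamma_{i+1}^\infty-\Gamma_i^\infty$. Write $(a,y,z)=(y_{i-1},y_i,y_{i+1})$. Segment $i$ contributes
\begin{multline*}
-\int_0^1\Big[ty\Big(\frac1a-v\Big)(y-a)\big(a+t(y-a)-1\big)+\Big(1-\frac{ty}a\Big)y(ty-1)\Big]dt\\
=\frac y6\big[a-2y+3-v(a-y)(a+2y-3)\big],
\end{multline*}
and segment $i+1$ contributes
\begin{multline*}
\int_0^1(1-t)\Big[z(tz-1)-(1-vy)(z-y)\big(y+t(z-y)-1\big)\Big]dt\\
=\frac y6\big[2y-z-3-v(y-z)(2y+z-3)\big].
\end{multline*}
The sum is $\frac v6\,y(a-z)(\lambda+3-a-y-z)$.

Finally, the matrix of the system \eqref{eq:sigma} has an inverse of supremum norm at most $\lambda$, so $\sigma$
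converges uniformly to the solution of
\[
v(\sigma^\infty_i-\Gamma^\infty_i)+\sum_{1\leq j<i}u_j(\sigma^\infty_i-\sigma^\infty_j)=0.
\]
Subtracting consecutive equations gives
$U_i(\sigma^\infty_{i+1}-\sigma^\infty_i)=v(\Gamma^\infty_{i+1}-\Gamma^\infty_i)$, which is the claim.
\end{proof}

For $u,u^*\in\Sigma$ define
\[
\Theta(u,u^*)=\sum_{i=1}^{n-1}(U_i-U_i^*)\big(F_i(u)-F_i(u^*)\big).
\]
We will choose $u^*$ close to the vertex $u^0=(0,\dots,0,\rho)$, at which the slowest type holds all the occupied
sites.

\begin{lem}\label{lem:positive}
If $\lambda\geq4$, there is a $u^*\in\Sigma$ with positive coordinates such that $\Theta(u,u^*)>0$ for all
$u\in\Sigma\setminus\{u^*\}$.
\end{lem}

\begin{proof}
We first work near $u^0$, using $U_1,\dots,U_{n-1}$ as affine coordinates on $\Sigma$. Put
$d_i=y_{i-1}-y_i=u_iy_{i-1}y_i$ and
\[
m_i=y_i^3(2y_{i-1}+3y_i+2y_{i+1}-2\lambda-6).
\]
The Jacobian of $F$ is tridiagonal, with
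\[
\frac{\partial F_i}{\partial U_i}=(d_i+d_{i+1})m_i,\qquad
\frac{\partial F_i}{\partial U_{i+1}}+\frac{\partial F_{i+1}}{\partial U_i}=d_{i+1}y_i^2y_{i+1}^2.
\]
At $u^0$ we have $m_i=\lambda^3(5\lambda-6)$ for $i<n-1$ and $m_{n-1}=\lambda^3(3\lambda-4)$. So $m_i\geq\lambda^4$
for all $i$ on a convex, relatively open neighborhood $\mathcal O$ of $u^0$ in $\Sigma$. Since
$y_i^2y_{i+1}^2\leq\lambda^4$, on $\mathcal O$ we get
\[
\sum_{i,j}\frac{\partial F_i}{\partial U_j}x_ix_j\geq\frac{\lambda^4}2\sum_{i=1}^{n-1}d_ix_i^2.
\]
This form is positive definite when all coordinates of $u$ are positive. Integrating along the segment from $u^*$
to $u$, we find that $\Theta(u,u^*)>0$ whenever $u,u^*\in\mathcal O$ are distinct and $u^*$ has positive
coordinates.

Next we show that $\Theta(u,u^0)>0$ for every $u\neq u^0$. Write $a=y_{n-2}$ and $y=y_{n-1}$, so that
$1\leq y\leq a\leq\lambda$ and $y<\lambda$. We have $F_i(u^0)=0$ for $i<n-1$ and
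$F_{n-1}(u^0)=-\lambda^2(\lambda-1)(\lambda-2)$. The last factor of $F_i$ is at least $-(2\lambda-3)$, and
$(U_i-v)y_i^2\leq\lambda-y_i$. Therefore
\[
\sum_{i=1}^{n-2}(U_i-v)F_i\geq-(2\lambda-3)\sum_{i=1}^{n-2}(\lambda-y_i)(y_{i-1}-y_{i+1})
=-(2\lambda-3)(\lambda-a)(\lambda-y),
\]
because the middle sum telescopes. Hence $\Theta(u,u^0)\geq(\lambda-y)f(a)$, where
\[
f(a)=-(2\lambda-3)(\lambda-a)+\frac y\lambda(a-1)(\lambda+2-a-y)+\frac{\lambda(\lambda-1)(\lambda-2)}y.
\]
This function is concave in $a$, so it suffices to check that it is positive at $a=\lambda$ and at $a=y$. We have
\begin{align*}
\lambda yf(\lambda)&=(\lambda-1)\big[\lambda^2(\lambda-2)-y^2(y-2)\big],\\
\lambda yf(y)&=(\lambda-y)\big[2y^3+(\lambda-4)y^2-(\lambda^2-2)y+\lambda(\lambda-1)(\lambda-2)\big].
\end{align*}
The first expression is positive since $y<\lambda$. The second is positive because
$2y^3-\lambda^2y\geq-\frac2{3\sqrt6}\lambda^3>-\frac13\lambda^3$, while
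$\lambda(\lambda-1)(\lambda-2)\geq\frac38\lambda^3$ for $\lambda\geq4$.

The set $\Sigma\setminus\mathcal O$ is compact, so $\Theta(\cdot,u^*)$ is positive on it for all $u^*$ close enough to
$u^0$. Any such $u^*\in\mathcal O$ with positive coordinates has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\lambda\geq4$, take $u^*$ from Lemma \ref{lem:positive}, and let $s=-\sigma^\infty(u^*)$. Summation by parts and
Lemma \ref{lem:formula} give
\[
\sum_{i=1}^n(u_i^*-u_i)\big(s_i+\sigma_i^\infty(u)\big)=\frac{\Theta(u,u^*)}{6\lambda^2}.
\]
The right side is bounded away from 0 on the compact set $\{u\in\Sigma:\min_iu_i=0\}$. Since
$\sigma\to\sigma^\infty$ uniformly, \eqref{eq:C} holds for $\delta_i=r^{-i}$ when $r$ is large. We fix such an $r$ and
apply Theorem \ref{thm:crit}, with $\ep$ as small as we wish. The kernel \eqref{eq:kernel} has finite range, and it
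is a nonincreasing function of $|z|$ because the convolution of two radially nonincreasing functions is radially
nonincreasing.
\end{proof}

\end{document}
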